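\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\newcommand{\argmin}{\mathop{\rm argmin}}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}
\def\eps{\varepsilon}

\begin{document}

\begin{center}
{\LARGE Proximal and gradient sequences do not oscillate.\\[4pt]
Finite identification without nondegeneracy for tame problems}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
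\end{center}

\bigskip
\noindent\textbf{Abstract.}
{\small
We consider iterations $x_{k+1}\in\partial\varphi_k(x_k)$, where the convex functions $\varphi_k$ form a semialgebraic family or, more generally, a family definable in a polynomially bounded o-minimal structure. This covers the proximal algorithm for nonconvex nonsmooth functions, the gradient method with stepsize at most $1/L$, and forward-backward splitting with a quadratic smooth part. The Kurdyka-\L ojasiewicz inequality is known to make the bounded sequences of these methods converge.

We prove that the sequences do not oscillate: every definable set contains either finitely many iterates or all but finitely many. This is the discrete-time, nonsmooth counterpart of the finiteness conjecture of Moussu and Kurdyka for gradient trajectories. It holds in every dimension, for bounded and unbounded sequences. Consequently supports, signs, ranks and sets of active constraints become constant after finitely many steps, without any strict complementarity, partial smoothness or constraint qualification. Every definable function of the iterates is eventually monotone, secants and tangents have limits, and so does the quotient of successive errors.}

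\section{Introduction}

\noindent{\bf The algorithms.}
Let $f:\R^n\to\R\cup\{+\infty\}$ be proper, not necessarily convex. The proximal algorithm
\begin{equation}\label{prox}
x_{k+1}\in\argmin\Big\{f(y)+\frac1{2\lambda_k}\|y-x_k\|^2:\ y\in\R^n\Big\}
\end{equation}
can be written as
\begin{equation}\label{algo}
x_{k+1}\in\partial\varphi_k(x_k),
\end{equation}
where $\varphi_k(x)=\sup_y\{\langle x,y\rangle-\frac12\|y\|^2-\lambda_kf(y)\}$ is {\em convex} and $\partial$ is the subdifferential of convex analysis. The gradient method $x_{k+1}=x_k-\lambda_k\nabla f(x_k)$ has the same form, with $\varphi_k=\frac12\|\cdot\|^2-\lambda_kf$, as soon as $\nabla f$ is $L$-Lipschitz and $\lambda_k\le1/L$. Thresholding and projection methods give further instances (Section \ref{S:appli}).

We fix a polynomially bounded o-minimal structure on the real field, for instance that of semialgebraic sets or that of globally subanalytic sets \cite{Dries,DM}. The word {\em definable} refers to this structure. Our only assumption is
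$$(\mathcal H)\quad\left\{\begin{array}{l}
\varphi:\R\times\R^n\to\R\cup\{+\infty\}\mbox{ is definable},\\
\varphi_k=\varphi(k,\cdot)\mbox{ is convex for each }k\in\N,\\
(x_k)_{k\in\N}\mbox{ satisfies (\ref{algo})}.
\end{array}\right.$$
Thus the stepsizes may be constant, or a definable function of $k$. The choice of $x_{k+1}$ in $\partial\varphi_k(x_k)$ is arbitrary.

\medskip
\noindent{\bf Beyond convergence.}
\L ojasiewicz \cite{Loja} and Kurdyka \cite{Kur} showed that bounded gradient trajectories of tame functions have finite length. This was carried over to gradient sequences in \cite{AMA} and to proximal sequences in \cite{AB}. Attouch, Bolte, Redont and Soubeyran \cite{ABRS} made it a general method for structured nonsmooth problems, with sparse recovery and rank reduction as motivating applications; see also \cite{ABS}. These theorems give a limit and an upper bound on the error. They do not say whether the sequence is itself tame. Two lines of research have met this question.

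The first is {\em identification}: do the support, the rank or the active constraints of $x_k$ settle down? The answer is positive when the objective is partly smooth and the limit satisfies a nondegeneracy condition of strict complementarity type \cite{Wright,HL,LFP}. This condition bears on the unknown limit and may well fail. Without it, Fadili, Malick and Peyr\'e \cite{FMP} confine the iterates, for mirror-stratifiable convex regularizers, to a range of strata. This leaves room for infinitely many switches.

The second concerns the {\em geometry of the approach}. Kurdyka, Mostowski and Parusi\'nski \cite{KMP} proved Thom's conjecture that the secants of an analytic gradient trajectory converge; see \cite{CH,DJK} for recent extensions, and \cite{BBMS} for directional alignment of generic gradient sequences. In \cite[Section 2]{KMP} one finds the much stronger {\em finiteness conjecture}, due to Moussu and Kurdyka: a trajectory enters and leaves a subanalytic set only finitely many times. Cases of low dimension are treated in \cite{KMP,Sanz,GS}. For algorithms the question presents an additional difficulty, since a sequence can jump over a hypersurface without meeting it.

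\medskip
\noindent{\bf Results and method.}
Our main result (Theorem \ref{T.main}) answers both questions for the iteration (\ref{algo}):

\smallskip
{\em Under $(\mathcal H)$, for each definable set $A$, either $x_k\in A$ for all large $k$, or $x_k\notin A$ for all large $k$.}

\smallskip\noindent
The same holds for the tuples $(k,x_k,\dots,x_{k+p})$. Finite identification (Corollary \ref{C.ident}) and the existence of limiting tangents and rates (Corollary \ref{C.asym}) follow at once.

The proof compares $(x_k)$ with a maximal Hardy field $H$ of sequences. The class of iterations (\ref{algo}) is stable under $x_k\mapsto(x_k-h_k)/\rho_k$, so we can zoom in around any $h\in H^n$ at any scale $\rho\in H$. A Kurdyka-\L ojasiewicz argument with moving data shows that bounded zooms converge, and that the distance from $x$ to $h$, unless it vanishes, always has a scale in $H$. Hence, if $x\notin H^n$, every approximation of $x$ by $H^n$ can be improved. We then show that some coordinates of $x$ almost obey a definable recurrence whose derivative is almost symmetric. An exact orbit of this recurrence enlarges $H$, which is a contradiction.

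Several ideas are borrowed. Hardy fields of sequences go back to Boshernitzan \cite{Bosh}. The distinction between extensions that create a new scale and immediate ones is taken from asymptotic differential algebra \cite{ADH}, and Lemma \ref{L.linear} plays the part that $\omega$-freeness plays there. The use of critical values on small spheres follows the spirit of \cite{KMP}. The final shadowing argument is of Levinson type \cite{BL}. No result on continuous-time trajectories is used.

\medskip
Section \ref{S:facts} collects the tools. Section \ref{S:main} contains the proof, and Section \ref{S:appli} gives applications and discusses the limits of the result.

\section{Elementary facts on tame families and Hardy fields}\label{S:facts}

We use freely cell decomposition, definable choice and dimension theory \cite{Dries,DM}. They imply that the curves of a definable family have uniformly bounded length if they lie in a fixed bounded set. We also need two deeper facts.

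\begin{itemize}
\item[(F1)] A definable family of subsets of $\R^n$ of dimension at most $m$ is covered by finitely many definable families, each of which consists, in some fixed orthonormal coordinates, of graphs of maps $\R^m\to\R^{n-m}$ with a common Lipschitz constant. This is the decomposition into L-regular cells with parameters \cite{KP}, followed by McShane's extension formula.
\item[(F2)] In an elementary extension of our structure generated over $\R$ by $N$ elements, the value group of the natural valuation has dimension at most $N$ over the field of exponents (the Wilkie inequality, \cite[Section 5]{DriesT}).
\end{itemize}

From now on Euclidean and operator norms are written $|\cdot|$. The letters $C,c$, when used as constants, are positive and may change from line to line.

\begin{lemma}\label{L.reg}
Let $\delta_a:\R^d\to\R^p$ be a definable family of maps. There are a constant $C$ and a definable family of closed nowhere dense sets $Y_a$ such that $\delta_a$ is $C^2$ off $Y_a$ and
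$$|D\delta_a(b)|\le C\,|\delta_a(b)|/\dist(b,Y_a).$$
\end{lemma}
\proof This is a standard estimate. We may take $p=1$. Choose $Y_a\neq\emptyset$ so that, on each component of its complement, $\delta=\delta_a$ is $C^2$ and is either zero, or nowhere zero with each $\partial_i\delta/\delta$ and $\partial_i(\partial_i\delta/\delta)$ of constant sign. Put $r=\dist(b,Y_a)$ and $\tau=r|\partial_i\delta/\delta|(b)$. In one of the directions $\pm e_i$ the function $|\partial_i\delta/\delta|$ does not decrease. So the largest $M$ of the four numbers $(\delta(b\pm re_i/2)/\delta(b))^{\pm1}$ is at least $e^{\tau/2}$. If $\tau$ were unbounded as a function of $(a,b)$, the definable function $t\mapsto\inf\{M:\tau\ge t\}$ would grow exponentially.\qed

\begin{lemma}[lifting]\label{L.lift}
Let $\Sigma$ be a $C^1$ manifold and let $p:\Sigma\to\R^d$, $q$, $\delta_1,\dots,\delta_r$ be $C^1$ maps on $\Sigma$, all definable with a parameter $a$. There are a constant $C$ and a definable family of closed nowhere dense sets $Y_{a,c}\subset\R^d$ with the following property. If $P\in\Sigma$ and $p(P)\notin Y:=Y_{a,q(P)}$, there is a linear map $\ell:\R^d\to T_P\Sigma$ such that
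$$dp\circ\ell=I,\qquad dq\circ\ell=0,\qquad|d\delta_j\circ\ell|\le C|\delta_j(P)|/\dist(p(P),Y)\quad(1\le j\le r).$$
\end{lemma}
\proof Let $N(P)\in[0,+\infty]$ be the infimum of the $N$ for which some $\ell$ satisfies the two equalities and $|d\delta_j\circ\ell|\le N|\delta_j(P)|$ for all $j$. Regard $a$ and $c$ as parameters, and let $N^*(b)$ be the supremum of $N$ on $\{p=b,\ q=c\}$. For $\tau>0$ choose definably a point $P(b)$ of this set with $N(P(b))\ge\min(N^*(b)/2,\tau)$. Taking $\ell=DP(b)$ and applying Lemma \ref{L.reg} to the maps $\delta_j\circ P$, we get $N(P(b))\le C/\dist(b,Y_\tau)$ with $Y_\tau$ nowhere dense and $C$ uniform. Hence $\{N^*=+\infty\}$ lies in the set of limit points of $Y_\tau$ as $\tau\to\infty$, which has dimension less than $d$. Off this set, repeat the argument with $N(P(b))\ge N^*(b)/2$.\qed

\begin{remark}\label{R.sym}{\rm
Let $\Sigma$ be a $C^2$ manifold of pairs $(\xi,\xi^+)$ with $\xi^+\in\partial\varphi_k(\xi)$, on which $\varphi_k(\xi)$ is $C^2$. The subgradient inequality gives $d\varphi_k=\langle\xi^+,d\xi\rangle$ on $\Sigma$. This form is therefore closed, which means that {\em the bilinear form $\langle d\xi(v),d\xi^+(v')\rangle$ is symmetric}.}
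\end{remark}

\noindent{\bf Hardy fields of sequences.}
We identify sequences that agree for large $k$, and we write $a^+$ for the shifted sequence $(a_{k+1})$. The notations $a\ll b$, $a\asymp b$, $a\sim b$ mean that $a/b$ tends to $0$, stays between two positive constants, tends to $1$.

A sequence $a$ in $\R^N$ is {\em non-oscillating} if each definable set contains $a_k$ for all large $k$ or for no large $k$. The sequences $g(a)$, with $g:\R^N\to\R$ definable, then form an ordered field $\R\langle a\rangle$, which is an elementary extension of our structure. We call $a$ {\em tame} if moreover $a^+=g(a)$ for some definable map $g$. In that case $\R\langle a\rangle$ is stable under the shift and its inverse. Indeed, take a definable set of least dimension that eventually contains $a$, and split it into pieces on which $g$ is injective or has an image of smaller dimension. The piece that contains $a$ is of the first sort, since its image contains $a^+$.

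\begin{definition}
A {\em Hardy field} is a directed union of fields $\R\langle a\rangle$ with $a$ tame.
\end{definition}

By Zorn's lemma there is a maximal Hardy field containing the sequence $(k)$. {\em We fix such a field $H$.} Maximality is used in the following form.

\begin{itemize}
\item[(M)] If $(a,u)$ is non-oscillating for every tuple $a$ from $H$, and $u^+=g(a,u)$ for one such tuple and some definable $g$, then the coordinates of $u$ belong to $H$.
\end{itemize}

A sequence of sets or maps is {\em $H$-definable} if it is obtained from a definable family by taking $a_k$ as parameter, for a tuple $a$ from $H$. We often omit the index $k$. A first-order property of $H$-definable data that holds for infinitely many $k$ holds for all large $k$.

Elements of $H$ are eventually monotone. Thus they have limits in $[-\infty,+\infty]$, the bounded ones have summable increments, and $\nu\ll\mu$ whenever $\nu,\mu\in H$ are positive, $\nu$ is summable and $\mu$ is not. The partial sums $S$ of $\mu\in H$ belong to $H$. Indeed $S-h$ is eventually monotone, hence of constant sign, for each $h\in H$, so (M) applies by cell decomposition. Recall that if $\mu>0$ is not summable, then $\mu/S^2$ is summable and $\mu/S$ is not (Abel-Dini). In particular an element of $H$ that is $O(\mu)$ for every nonsummable positive $\mu\in H$ is summable.

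\section{Non-oscillation of the iterates}\label{S:main}

\subsection{A descent principle with moving data}

We use two kinds of parameters $b$. In the first, $b=k$, and ``eventually'' means ``for large $k$''. In the second, $b=(k,R)$ with $R>0$, and the positive elements of $H$ are split into a lower part $\mathcal L$ and an upper part $\mathcal L'$, possibly empty, both stable under multiplication by positive constants. A {\em zone} is a set
$$\{(k,R):\ k\ge k_0,\ \underline\rho_k<R<\overline\rho_k\},\qquad\underline\rho\in\mathcal L\cup\{0\},\quad\overline\rho\in\mathcal L'\cup\{+\infty\},$$
and ``eventually'' means ``on some zone''. In both cases, cell decomposition shows that an $H$-definable property of $b$ eventually holds or eventually fails, so $H$-definable functions of $b$ have limits. Here $o(1)$ stands for a quantity that is eventually smaller than any given positive constant.

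Given finitely many elements of $H$, eventually $R$ is at distance at least $R/2$ from them. By Lemma \ref{L.reg}, each $H$-definable $\delta$ eventually satisfies
\begin{equation}\label{zone}
R\,|\partial_R\delta|\le C|\delta|.
\end{equation}
For $b=(k,R)$ and $b'=(k,R')$ put $d(b,b')=|\log(R/R')|$. For parameters of the first kind put $d(k,k)=0$. If $\delta$ is bounded, we subtract its limit and deduce from (\ref{zone}) that
\begin{equation}\label{slow}
|\delta(b)-\delta(b')|\le o(1)\,d(b,b')\quad\mbox{as long as $d(b,b')$ stays bounded.}
\end{equation}

\begin{definition}
A {\em descent system} consists of a bounded definable set $\Y$, $H$-definable functions $G_b:\Y\to\R\cup\{-\infty\}$, and an $H$-definable set of {\em moves} $(b,y)\to(b^+,y^+)$, along which $k$ increases by $1$ and $G:=G_b(y)$ is finite. With $s=|y^+-y|$ we require:

\noindent{\rm(D)} for each move there is $\eta\in[1/C,C]$ such that
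$$G_b(\tilde y)\le G+\eta\,(|\tilde y-y^+|^2-s^2)\qquad\forall\tilde y\in\Y;$$
{\rm(P)} to each $H$-definable function $\gamma(b)$ is attached an $H$-definable map $b\mapsto b^\gamma$, which increases $k$ by $1$ and (for the second kind) eventually takes its values in any given zone. Eventually the distances $d(b^+,b^\gamma)$ and $d(b^\gamma,b^{\gamma'})$ are bounded, and
$$d(b^+,b^\gamma)\le C_\gamma\,(s+|G-\gamma(b)|),\qquad d(b^\gamma,b^{\gamma'})\le C_{\gamma,\gamma'}|\gamma(b)-\gamma'(b)|.$$
\end{definition}

One should think of $b^\gamma$ as the next parameter, predicted from the level $\gamma$. For the first kind, $b^\gamma=k+1$ and (P) is automatic.

Call an $H$-definable function $\nu(b)$ {\em $\gamma$-summable} if eventually $|\nu(b)|\le\chi(b)-\chi(b^\gamma)$ for some bounded $H$-definable $\chi$. These functions form a vector space. It contains $k^{-2}$, and it contains $|\delta(b^\gamma)-\delta(b)|$ for each bounded $H$-definable map $\delta$, because each component of this increment eventually has constant sign. Say that $\gamma'$ is {\em equivalent} to $\gamma$ if $\gamma'-\gamma$ is $\gamma$-summable. By (\ref{slow}) and (P), $|\chi(b^\gamma)-\chi(b^{\gamma'})|\le o(1)|\gamma-\gamma'|$. It follows that this relation is symmetric and that equivalent functions have the same summable functions. So it is an equivalence relation.

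\begin{lemma}[transport]\label{L.transport}
Let $A_b$ be an $H$-definable family of nonempty subsets of a fixed bounded set. For each $\gamma$ there is a $\gamma$-summable $\nu$ such that eventually every move satisfies
$$\sup\{\dist(a,A_b):\ a\in A_{b^+}\}<\nu(b)+o(1)\,(s+|G-\gamma(b)|).$$
\end{lemma}
\proof Put $e(b,b')=\sup\{\dist(a,A_b):a\in A_{b'}\}$. Let $b'$ be an $H$-definable function of $b$. Choose $a(b)$ in the closure of $A_{b'}$ where the supremum is attained, and put $\delta(b)=\dist(a(b),A_b)$. Since $\delta(b')\le|a(b')-a(b)|$,
$$e(b,b')=\delta(b)\le|\delta(b)-\delta(b')|+|a(b)-a(b')|.$$
With $b'=b^\gamma$ this shows that $e(b,b^\gamma)$ is $\gamma$-summable. If instead $b'$ has the same $k$ as $b$ and $d(b,b')$ is bounded, it gives $e(b,b')\le o(1)d(b,b')$ by (\ref{slow}). This bound is uniform in $b'$, by definable choice, since $d(b,b')$ is comparable to $|R'/R-1|$. Conclude with $e(b,b^+)\le e(b,b^\gamma)+e(b^\gamma,b^+)$ and (P).\qed

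\begin{lemma}[Kurdyka-\L ojasiewicz inequality with parameters]\label{L.KL}
There are $H$-definable functions $c_1(b),\dots,c_p(b)$, $p\ge1$, and a bounded $H$-definable function $\psi(b,c)$, continuous and nondecreasing in $c$ and piecewise $C^1$, such that eventually every move satisfies

{\rm(i)} $\min_j|G-c_j|\le Cs$;

{\rm(ii)} if $s>0$, then $\partial_c\psi(b,c)\ge1/s$ for almost all $c\in[G-s^2,G]$.
\end{lemma}
\proof Let $s_*(b,c)$ be the infimum of $s$ over the moves with parameter $b$ and $G=c$. Along a definable curve of such moves, parametrized by $c$, property (D) gives $1\le Cs\,|dy/dc|$ off a finite set. So $s_*(b,\cdot)$ cannot vanish on an interval, for otherwise $\Y$ would contain a definable family of curves of unbounded length. Where $0<s_*<+\infty$, let $y(b,c)$ be the origin of a move with $s\le2s_*$, chosen definably. Put $y(b,c)=0$ elsewhere.

By cell decomposition and Lemma \ref{L.reg} we can choose the $c_j$ so that, on the complementary intervals: the components of $y(b,\cdot)$ are monotone and $C^2$; every move with $G=c$ satisfies $1\le Cs|\partial_cy(b,c)|$; and $|\partial_cy|$ changes by a bounded factor when $c$ moves by at most $\frac12\min_j|c-c_j|$. As $\int|\partial_cy|\,dc\le C$, we get $|\partial_cy|\min_j|c-c_j|\le C$, whence (i). Let $C_0$ bound $3s^2$ and put
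$$\psi(b,c)=C\int_{-\infty}^c\Big(\sum_l|\partial_cy_l(b,c')|+\sum_j\frac{{\bf 1}_{|c'-c_j|\le C_0}}{\sqrt{|c'-c_j|}}\Big)dc'.$$
This function is bounded and $H$-definable. For $C$ large, (ii) comes from the first sum if $\min_j|G-c_j|\ge2s^2$, and from the second sum otherwise.\qed

Choose one $c_j$ in each equivalence class that they meet, and call these representatives $\gamma_1<\dots<\gamma_N$. Let $\beta_i=(\gamma_i+\gamma_{i+1})/2$, $\beta_0=-\infty$, $\beta_N=+\infty$. The {\em index} of a point $(b,y)$, or of a move starting there, is the $i$ for which $\beta_{i-1}\le G_b(y)<\beta_i$. For a move of index $i$ we put
$$\eps=s+|G-\gamma_i(b)|.$$

\begin{proposition}[descent principle]\label{P.descent}
In a descent system the following hold.

{\rm(i)} Let $\beta$ be $H$-definable and equivalent to none of the $\gamma_i$. Then eventually every move with $G_b(y)<\beta(b)$ satisfies $G_{b^+}(y^+)<\beta(b^+)$.

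{\rm(ii)} There is a constant $C$ such that, along any chain of consecutive moves starting from points of a suitable zone (from large $k$, for the first kind), the index does not increase and $\sum\eps\le C$.
\end{proposition}
\proof We first check that there are $\gamma_i$-summable functions $\nu_i$ such that moves of index $i$ eventually satisfy
\begin{equation}\label{near}
\eps\le C(s+\nu_i).
\end{equation}
Let $c_l$ be given by Lemma \ref{L.KL}(i), and let $\gamma_j$ be equivalent to $c_l$. If $j=i$ the claim is clear. If $j\ne i$, then $|c_l-\gamma_j|\le o(1)|\gamma_i-\gamma_j|$ while $|G-\gamma_j|\ge\frac12|\gamma_i-\gamma_j|$. Hence $|G-\gamma_i|\le|G-\gamma_j|\le2|G-c_l|$.

(i) Suppose that a move of index $i$ violates the claim. Apply Lemma \ref{L.transport} to the sets $\{G_b\ge\beta\}$, which we may assume nonempty. With (\ref{near}) we find $\tilde y$ such that $G_b(\tilde y)\ge\beta>G$ and $|\tilde y-y^+|\le\nu+s/2$, where $\nu$ is $\gamma_i$-summable. By (D), $s\le2\nu$ and $\beta-G\le C\nu^2$. So $|\beta-\gamma_i|\le C(\nu+\nu_i)$, which eventually fails.

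(ii) If $\beta_i$ were equivalent to $\gamma_j$, so would be both $\gamma_i$ and $\gamma_{i+1}$, which lie within $2|\beta_i-\gamma_j|$ of $\gamma_j$. Hence (i) applies to the $\beta_i$, and the index does not increase. It remains to treat a chain of constant index $i$.

Put $\Psi_b(y)=\psi(b,G_b(y))$, with $\psi(b,-\infty)=0$. Apply Lemma \ref{L.transport} to the graphs of the $\Psi_b$. We obtain a positive $\gamma_i$-summable $\nu$ and, for each move, a point $\tilde y$ with
\begin{equation}\label{tilde}
|\tilde y-y^+|+|\Psi_b(\tilde y)-\Psi_{b^+}(y^+)|\le\nu+o(1)s.
\end{equation}
The motion of the data may raise $G$, and this would be costly where $\psi$ is steep. We therefore truncate the slope:
$$\Theta(b,c)=\int_{-\infty}^c\min\Big(\partial_c\psi(b,c'),\frac1{\nu(b)}\Big)dc'.$$
This function is bounded and $H$-definable. It has the form $\theta_b(\psi(b,c))$, where the $\theta_b$ are $H$-definable $1$-Lipschitz functions on a fixed bounded interval. By (\ref{tilde}) and Lemma \ref{L.transport} applied to the graphs of the $\theta_b$,
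$$\Theta(b^+,G_{b^+}(y^+))\le\Theta(b,G_b(\tilde y))+\nu'+o(1)s,$$
with $\nu'$ $\gamma_i$-summable. If $s\ge4\nu$, then $|\tilde y-y^+|\le s/2$, so $G_b(\tilde y)\le G-cs^2$ by (D). As $\partial_c\Theta\ge1/s$ on $[G-s^2,G]$, we get $\Theta(b,G_b(\tilde y))\le\Theta(b,G)-cs$. If $s<4\nu$, then $G_b(\tilde y)\le G+C\nu^2$, so $\Theta(b,G_b(\tilde y))\le\Theta(b,G)+C\nu$. In both cases
$$\Theta(b^+,G_{b^+}(y^+))-\Theta(b,G)\le-cs+\hat\nu,$$
with $\hat\nu\ge\nu_i$ $\gamma_i$-summable. Finally, for some bounded $\chi$, (\ref{slow}), (P) and (\ref{near}) give
$$\hat\nu\le\chi(b)-\chi(b^{\gamma_i})\le\chi(b)-\chi(b^+)+o(1)(s+\hat\nu).$$
So the bounded function $\Theta+3\chi$ decreases by at least $c(s+\hat\nu)$ at each move, and (\ref{near}) ends the proof.\qed

\subsection{Convergence at a given scale}

Assume $(\mathcal H)$ from now on, and write $x$ for the sequence $(x_k)$. Given $h\in H^n$ and a positive $\rho\in H$, put $y_k=(x_k-h_k)/\rho_k$ and
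$$G_k^\rho(y)=\frac{|y|^2}2-\frac{\varphi_k(h_k+\rho_ky)-\langle h_{k+1},\rho_ky\rangle}{\rho_k\rho_{k+1}}.$$
The last fraction is convex in $y$ and has the subgradient $y_{k+1}$ at $y_k$. This is exactly (D) with $\eta=1/2$. On each ball $\Y=\{|y|\le K\}$ we thus have a descent system of the first kind, whose moves are the pairs $(y,y^+)$ satisfying this subgradient relation.

\begin{proposition}\label{P.ball}
{\rm(i)} If $(y_k)$ is bounded, then $\sum|y_{k+1}-y_k|<+\infty$.

{\rm(ii)} Let $K>0$, and let $g<g'$ be elements of $H$ with $g'-g$ not summable. For large $k$ there is no $l>k$ such that $G^\rho_k(y_k)\le g_k$, $G^\rho_l(y_l)\ge g'_l$ and $|y_j|\le K$ for $k\le j\le l$.
\end{proposition}
\proof Item (i) is Proposition \ref{P.descent}(ii). The levels $g+t(g'-g)$, $0<t<1$, are pairwise inequivalent, so Proposition \ref{P.descent}(i) applies to one of them. This gives (ii).\qed

\subsection{Existence of a scale}

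\begin{proposition}\label{P.scale}
Let $h\in H^n$ with $x\neq h$. There is a positive $\rho\in H$ such that $(x-h)/\rho$ converges to a nonzero limit.
\end{proposition}
\proof Replacing $\varphi_k$ by the $H$-definable convex function $\varphi_k(h_k+\cdot)-\langle h_{k+1},\cdot\rangle$, we may assume that $h=0$. Put $R_k=|x_k|$. By Proposition \ref{P.ball}(i) it suffices to find $\rho$ with $0<\limsup R_k/\rho_k<+\infty$. Suppose there is none. The positive elements of $H$ are then split into
$$\mathcal L=\{\rho:\limsup R_k/\rho_k=+\infty\},\qquad\mathcal L'=\{\rho:R_k/\rho_k\to0\},$$
and we use the corresponding zones. The points $(k,R_k)$ visit each zone infinitely often. One of three cases occurs:

(A) $(k,R_k)$ lies in any given zone for all large $k$;

(B) for some $\rho\in\mathcal L$, hence for all larger ones, $R_k\le\rho_k$ infinitely often;

(C) $\mathcal L=\emptyset$ and $R_k=0$ infinitely often.

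\smallskip\noindent{\em Step 1: the size of the next iterate. Exclusion of {\rm(C)}.}
Partition the unit sphere into finitely many definable sets $\Omega$ of diameter at most $1/4$, and put
$$t_\Omega(k,R)=\inf\{|\xi|:\ \xi\in\partial\varphi_k(R\theta),\ \theta\in\Omega\}\in[0,+\infty].$$
If the direction of $x_k$ lies in $\Omega$, then $t_\Omega(k,R_k)\le R_{k+1}$. Suppose next that the direction of $x_{k+1}\ne0$ lies in $\Omega$, and let $R\ge2R_k$, $R>0$. For $\theta,\xi$ as above, monotonicity of $\partial\varphi_k$ yields
$$\tfrac32R|\xi|\ge\langle\xi,R\theta-x_k\rangle\ge\langle x_{k+1},R\theta-x_k\rangle\ge\tfrac14RR_{k+1},$$
so that
\begin{equation}\label{cap}
R_{k+1}\le6\,t_\Omega(k,R).
\end{equation}

In case (C), there is an $\Omega$ such that, infinitely often, $x_k=0$ and $x_{k+1}\neq0$ has its direction in $\Omega$. By (\ref{cap}) the element $t^0=\min(1,\inf_Rt_\Omega(\cdot,R))$ of $H$ is positive. But $R_{k+2}\ge t^0_{k+1}$ for these $k$, which contradicts $\mathcal L=\emptyset$.

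On a suitable zone, each $t_\Omega$ is identically $0$, identically $+\infty$, or finite and positive. Only the last sort can be attached to the direction of a late iterate lying in the zone. Group these functions according to their order of magnitude, and choose representatives $t_1\ll t_2\ll\cdots$. A late iterate $x_k$ in the zone thus receives a {\em rank} $l(k)$. By (\ref{cap}) and (\ref{zone}) there are $C_1\ge1$ and a zone $W_0$, with bounds $\underline\rho,\overline\rho$, on which $t_{l+1}\ge4C_1^2t_l$ and
\begin{equation}\label{rank}
t_{l(k)}(k,R_k)\le C_1R_{k+1},\qquad R_{k+1}\le C_1t_{l(k+1)}(k,R)\quad\mbox{if }R\ge R_k,\ (k,R)\in W_0.
\end{equation}
Each inequality holds whenever the rank appearing in it is defined. In particular the rank does not decrease along consecutive iterates in $W_0$. In case (A) it becomes constant.

In case (B), take $\rho\in\mathcal L$ as in (B) with $\rho>\underline\rho$. An {\em excursion above $\rho$} is a maximal interval $a<k<e$ on which $R_k>\rho_k$. There are infinitely many. Put $m_l(k)=\inf\{t_l(k,R)/\rho_{k+1}:\rho_k\le R<\overline\rho_k\}$, so that $m_l\in H$ and $m_{l+1}\ge4C_1^2m_l$. If $l\le l'$ are the first and last ranks of a late excursion, (\ref{rank}) gives
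$$1<R_{a+1}/\rho_{a+1}\le C_1m_l(a),\qquad m_{l'}(e-1)\le C_1R_e/\rho_e\le C_1.$$
So for a pair $(l,l')$ that occurs infinitely often, $l=l'$ is the only rank for which $\lim m_l\in[1/C_1,C_1]$. Thus all late excursions have one and the same rank. Moreover, with $\Lambda=2C_1^2$, which does not depend on $\rho$,
\begin{equation}\label{over}
R_{a+1}\le\Lambda\rho_{a+1},\qquad R_e\ge\rho_e/\Lambda\qquad\mbox{for all late excursions above }\rho.
\end{equation}
Applied to $2\Lambda\rho$, this shows that a late iterate above $2\Lambda\rho$ has its successor above $\rho$.

In both cases (A) and (B) we have therefore found a function $t=t_l$, a constant $C_2$ and a zone such that every late iterate in this zone satisfies
\begin{equation}\label{size}
t(k,R_k)/C_2\le R_{k+1}\le C_2\,t(k,R_k).
\end{equation}
For $\rho\in\mathcal L'$ we have $t(k,R)/\rho_{k+1}\to0$ along the zones, by (\ref{size}). For $\rho\in\mathcal L$ this quotient tends to $+\infty$. This is clear in case (A), and in case (B) it follows from (\ref{over}) applied to large multiples of a sufficiently large element of $\mathcal L$. So $(k+1,t(k,R))$ eventually lies in any given zone.

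\smallskip\noindent{\em Step 2: a descent system on the sphere.}
Let $\Y$ be the unit sphere and $G_b(\theta)=-\varphi_k(R\theta)/(R\,t(b))$. The moves are defined by $R^+\theta^+\in\partial\varphi_k(R\theta)$ and $t/C_2\le R^+\le C_2t$, with $b^+=(k+1,R^+)$. The subgradient inequality is (D) with $\eta=R^+/(2t)$.

Given $\gamma$, put $\tau_\gamma=-\partial_R(Rt\gamma)$ and $\delta=Rt\,(G-\gamma)$. Decompose the set of moves at time $k$ into smooth pieces. On each of them, by Remark \ref{R.sym},
$$d\delta=(\tau_\gamma-R^+\langle\theta^+,\theta\rangle)\,dR-RR^+\langle\theta^+-\theta,d\theta\rangle.$$
Lemma \ref{L.lift} eventually provides a tangent vector with $dR=1$, $|d\delta|\le C|\delta|/R$ and $|d\theta|\le C/R$. As $\langle\theta^+,\theta\rangle=1-s^2/2$, we obtain
\begin{equation}\label{radial}
|R^+-\tau_\gamma|\le C_\gamma\,t\,(s+|G-\gamma|).
\end{equation}
Also $|\tau_\gamma-\tau_{\gamma'}|\le C_{\gamma,\gamma'}t|\gamma-\gamma'|$ by (\ref{zone}). So (P) holds with $b^\gamma=(k+1,\bar\tau_\gamma)$, where $\bar\tau_\gamma$ is the point of $[t/C_2,C_2t]$ nearest to $\tau_\gamma$. Let $W$ be a zone on which (\ref{size}), Proposition \ref{P.descent}(ii) and these estimates for the $\gamma_i$ hold. Write $\eps_k$ for the value of $\eps$ at the $k$-th step.

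\smallskip\noindent{\em Step 3: exclusion of {\rm(A)}.}
The index takes a final value $i$. Put $\ell_k=\log R_k$ and $F_k(\ell)=\log\bar\tau_{\gamma_i}(k,e^\ell)$. By (P), the errors $\ell_{k+1}-F_k(\ell_k)$ are summable. The derivative $F_k'=R\,\partial_R\bar\tau_{\gamma_i}/\bar\tau_{\gamma_i}$ is $H$-definable as a function of $b$. Hence on $[\ell_k-1,\ell_k+1]$ we have either $|F_k'|\le1$ for all large $k$, or $|F_k'|\ge1$ for all large $k$. In the first case the exact orbit of the maps $F_k$ issued from $\ell_{k_0}$, with $k_0$ large, stays within distance $1$ of $(\ell_k)$. In the second case the backward orbit issued from $\ell_M$ does so on $[k_0,M]$, and we let $M\to\infty$ along a subsequence.

We obtain a sequence $\rho\asymp R$ with $\rho_{k+1}=\bar\tau_{\gamma_i}(k,\rho_k)$. It eventually lies in each zone, so it compares with every element of $H$. By cell decomposition and (M), $\rho\in H$. This contradicts our initial supposition.

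\smallskip\noindent{\em Step 4: exclusion of {\rm(B)}.}
Choose $\rho\in\mathcal L$ as in (B), above the lower bound of $W$, and put $r=R/\rho$, $y=x/\rho$. Define
$$g_i(k,r)=\frac{r^2}2+\frac{Rt\gamma_i}{\rho\rho^+},\qquad v_i(k,r)=-\frac{\partial_rg_i}r=\frac{\tau_{\gamma_i}}{r\rho^+}-1.$$
As a function of $(k,R)$, $v_i$ is unchanged when $\rho$ is multiplied by a constant. Apply cell decomposition and Lemma \ref{L.reg} to $v_i(k,\cdot)$; each exceptional value of $r$ is bounded or tends to infinity with $k$. After multiplying $\rho$ by a large constant, we therefore have the following. For every $K$ and all large $k$, on $1\le r\le2K$ each $v_i$ has a fixed sign ($+$, $-$ or $0$) and $r|\partial_rv_i|\le C|v_i|$. Here and below, constants without a subscript $K$ are independent of $K$. It follows that
\begin{equation}\label{harnack}
|g_i(k,2r)-g_i(k,r)|\ge c\,r^2|v_i(k,r)|\qquad(1\le r\le K).
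\end{equation}
Consider a late iterate with $1<r_k\le K$ and index $i$. By (\ref{over}) at the finitely many levels $\Lambda^j\rho$ involved, $r_{k+1}/r_k\in[\Lambda^{-2},\Lambda^2]$. So $t\asymp r\rho^+$ at this iterate, and (\ref{radial}) and the definition of $\eps_k$ give
\begin{equation}\label{two}
|r_{k+1}/r_k-1-v_i(k,r_k)|\le C\eps_k,\qquad|G^\rho_k(y_k)-g_i(k,r_k)|\le Cr_k^2\eps_k.
\end{equation}
Call the iterate {\em rising} if $v_i>0$ and $G^\rho_k(y_k)\ge g_i(k,2r_k)$. Call it {\em falling} if $v_i<0$ and $G^\rho_k(y_k)\le g_i(k,2r_k)$. By (\ref{harnack}) and (\ref{two}), $v_i\le C\eps_k$ unless the iterate is rising, and $v_i\ge-C\eps_k$ unless it is falling.

The sequence performs infinitely many {\em ascents} from $r\le1$ to $r>K$, alternating with {\em descents} from $r>K$ to $r\le1$; in both, the intermediate iterates lie in $1<r\le K$. Over the intermediate iterates of a late ascent, $\sum\log(r_{k+1}/r_k)\ge\log(K/\Lambda)$ by (\ref{over}), whereas $\sum\eps_k\le C$. Fix $K$ large. Then the $v_i(k,r_k)$ add up to at least $1$ over the rising iterates of the ascent. Likewise, each late descent contains a falling iterate.

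For the $q$-th ascent choose an index $i_q$ whose rising iterates contribute at least $1/N$ to that sum. Let $j_q$ be the index of a falling iterate in the following descent. Between these iterates the sequence stays in $W$, so $j_q\le i_q$. The signs of $v_{i_q}$ and $v_{j_q}$ differ, so $j_q<i_q$. Since $i_{q+1}\ge i_q$ infinitely often, there is a pair $i>j$ such that $(i_{q+1},j_q)=(i,j)$ for infinitely many $q$. Put
$$g=g_j(\cdot,2K),\qquad g'=g_i(\cdot,2K).$$
These are elements of $H$, and $g<g'$. By (\ref{zone}), on $1\le r\le2K$,
$$0<v_i\le v_i-v_j=|\partial_r(g_i-g_j)|/r\le C_K\,(g'-g).$$
In view of the choice of $i_{q+1}$, the sequence $g'-g$ is not summable. Now $g_j$ increases and $g_i$ decreases with $r$. So $G^\rho\le g$ at the falling iterate of the $q$-th descent, and $G^\rho\ge g'$ at a rising iterate of the next ascent. In between, $|y_k|\le K$. This contradicts Proposition \ref{P.ball}(ii).\qed

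\subsection{An approximate recurrence}\label{S:rec}

{\em Throughout this subsection we assume that $x\notin H^n$.} A positive $\rho\in H$ is a {\em radius} if $x-h=O(\rho)$ for some $h\in H^n$, called a {\em center} for $\rho$. The letters $\rho,\sigma$ now denote radii. By Proposition \ref{P.ball}(i), with $\kappa_\rho=\rho^+/\rho$,
\begin{equation}\label{E}
E_{\rho,h}:=x^+-h^+-\kappa_\rho(x-h)\quad\mbox{satisfies}\quad\sum|E_{\rho,h}|/\rho^+<+\infty.
\end{equation}
Let $y_\infty$ be the limit of $(x-h)/\rho$. Proposition \ref{P.scale}, applied to $h+\rho y_\infty$, shows that {\em for each radius $\rho$ there is a radius $\sigma\ll\rho$.} ``For small $\rho$'' means ``for all radii below some radius''. A sequence is {\em flat} if it is $O(\rho)$, hence $o(\rho)$, for every radius $\rho$. A positive element of $H$ is either a radius or flat. We write $\nu$ for a positive summable element of $H$, which may change from line to line, and $\mu$ for a positive nonsummable one.

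If $Z$ is $H$-definable and $h$ is a center for $\rho$, then $\dist(x,Z)$ differs by $O(\rho)$ from $\dist(h,Z)\in H$. So $\dist(x,Z)$ is either flat or bounded below by a radius. Choose $Z$ of least dimension $m$ such that $\dist(x,Z)$ is flat. Proposition \ref{P.scale} gives $m\ge1$. By (F1) we may assume, after a fixed rotation, that $Z_k=z_k(\R^m)$, where the maps $z_k$ are $H$-definable and uniformly Lipschitz, and $\pi\circ z_k=I$ for the projection $\pi$ onto the first $m$ coordinates. Put
$$u=\pi x,\qquad w=x-z(u).$$
Then $w$ is flat and $\pi w=0$. If $g$ is $H$-definable on $\R^m$, we write $g(u)$ for the sequence $(g_k(u_k))$.

\begin{lemma}\label{L.gen}
{\rm(i)} If $Y\subset\R^m$ is $H$-definable and nowhere dense, then $\dist(u,Y)$ is bounded below by a radius. Hence each $H$-definable subset of $\R^m$ contains the ball $B(u,\sigma)$ for all large $k$, or misses it for all large $k$, if $\sigma$ is small.

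{\rm(ii)} If $g$ is $H$-definable and $\sigma$ is small, then $g$ is $C^2$ and $|Dg|\le|g|/\sigma$ on $B(u,\sigma)$. In particular, for scalar $g$, we have $g(u')=g(u)(1+O(|u'-u|/\sigma))$ on this ball.

{\rm(iii)} If moreover $g(u)$ is bounded, then $|g(u)^+-g(u)|\le\nu+C|E_{\sigma,h}|/\sigma^+$ for some $\nu,\sigma,h$.
\end{lemma}
\proof (i) The set $z(Y)$ has dimension less than $m$, so $\dist(x,z(Y))$ is bounded below by a radius. It is at most $|w|+C\dist(u,Y)$. For the second claim take for $Y$ the boundary of the set, and note that $B(u,\sigma)$ contains a point of $H^m$. Item (ii) follows from (i) and Lemma \ref{L.reg}. For (iii), take $\sigma$ as in (ii) and $h$ with $x-h=o(\sigma)$. The maps $\tilde g_k(y)=g_k(\pi h_k+\sigma_ky)$ are uniformly bounded and Lipschitz on $|y|\le1/2$. Lemma \ref{L.transport}, applied to their graphs, gives $\sup|\tilde g_{k+1}-\tilde g_k|\le\nu_k$. Evaluate at $y=(u-\pi h)/\sigma$.\qed

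So the real sequences $g(u)$ form an ordered field $H\langle u\rangle$, and each of its nonzero elements is $\sim$ to an element $g(\pi h)$ of $H$.

By (\ref{E}), any finitely many of the sets $\{k:|E_{\rho,h}|\le\mu\rho^+\}$ have an infinite intersection. Fix a nonprincipal ultrafilter $\U$ on $\N$ that contains them all. A sequence is {\em negligible} if, along $\U$, it is $O(\mu\rho^+)$, hence $o(\mu\rho^+)$, for all $\mu$ and $\rho$. By Lemma \ref{L.gen}(iii), bounded elements of $H\langle u\rangle$ have increments that are summable, and are $O(\mu)$ along $\U$ for every $\mu$. Applying this to $(z(u)-h)/\rho$ and subtracting from $(x-h)/\rho$, we get
\begin{equation}\label{w}
w^+-\kappa_\rho w=O(\mu\rho^+)\quad\mbox{along $\U$, for all }\rho,\mu.
\end{equation}

Split the graph of $\partial\varphi_k$ into finitely many $H$-definable $C^2$ manifolds. Along $\U$ the point $(x_k,x_{k+1})$ lies in one of them, say $\Sigma$. We regard $x,x^+,u,u^+,w,w^+,E_{\rho,h}$ as functions on $\Sigma$, and we choose the splitting so that the finitely many functions used in each argument are $C^2$. Put $J=Dz(u)$. This sequence of matrices is bounded, so $J^+-J\to0$.

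\begin{proposition}\label{P.T}
There is an $H$-definable map $T:\R^m\to\R^m$ such that $e:=u^+-T(u)$ is negligible and $\sum|e|/\rho^+<+\infty$ for every radius $\rho$. Moreover, with $A=DT(u)$,
\begin{equation}\label{A}
\mbox{for each $\rho$, the sequence $|A-\kappa_\rho I|\,\sigma/\rho^+$ is summable for small $\sigma$.}
\end{equation}
\end{proposition}
\proof Suppose that, for some coordinate $j$, no difference $u_j^+-g(u)$ is negligible. Until further notice all estimates are taken along $\U$.

Put $R=|w|$, $\theta=w/R$ and $\kappa^*=\langle w^+,w\rangle/R^2$; if $R=0$ along $\U$, put $\theta=0$ and $\kappa^*=0$. Let $w^\perp=w^+-\kappa^*w$. By (\ref{w}) and orthogonality, $w^\perp$ is negligible and $(\kappa^*-\kappa_\rho)R=O(\mu\rho^+)$ for all $\rho,\mu$. We distinguish two cases.

(a) $R\le\zeta$ for some flat positive $\zeta\in H$. Put $\kappa_\zeta=\zeta^+/\zeta$. Since $|\kappa_\rho-\kappa_\zeta|\zeta/\rho^+=|\zeta/\rho-\zeta^+/\rho^+|$ is summable, $(\kappa^*-\kappa_\zeta)R$ is negligible.

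(b) There is no such $\zeta$. If $R=0$, we treat this as case (a) with $\kappa_\zeta=0$. Otherwise each element of $H\langle u\rangle$ is, in absolute value, $\ll R$ or $\gg R$.

Apply Lemma \ref{L.lift} with $p=u_j^+$ and $q=u$. The exceptional set consists of finitely many elements of $H\langle u\rangle$, so by our supposition it is at distance at least $\mu\rho^+$ from $u_j^+$, for some $\mu,\rho$. Fix them, and put $\omega=\mu\rho^+$ and $E=E_{\rho,h}$. We get a tangent vector $v'$ with
$$du(v')=0,\qquad du_j^+(v')=1,\qquad|d\delta(v')|\le C|\delta|/\omega$$
for $\delta=w$, $\delta=w^\perp$ and, in case (a), $\delta=\kappa^*-\kappa_\zeta$. Put $\xi=du^+(v')$ and $\alpha=R\,d\kappa^*(v')$. Then $|\xi|\ge1$, $dx(v')=dw(v')$, and
$$dE(v')=J^+\xi+\alpha\theta+dw^\perp(v')+(\kappa^*-\kappa_\rho)dw(v')=J^+\xi+\alpha\theta+o(1).$$
In case (a) we have $\alpha=o(1)$, and we reset $\alpha=0$.

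Apply Lemma \ref{L.lift} again, with $p=u$. For some $\sigma$ it gives $v_1$ with $du(v_1)=\xi$, $|dw(v_1)|\le R|\xi|/\sigma$ and $|dE(v_1)|\le|E||\xi|/\sigma$. In case (b), apply it once more with $p=R$ and $q=u$. The exceptional set is at distance at least $R/2$ from $R$. With $\theta_\infty=\lim_\U\theta$ we obtain $v_2$ such that
$$du(v_2)=0,\qquad dR(v_2)=\alpha,\qquad|d\theta(v_2)|\le C|\alpha||\theta-\theta_\infty|/R,\qquad|dE(v_2)|\le C|\alpha||E|/R.$$
In case (a) put $v_2=0$. Let $v=v_1+v_2$ and $X=J\xi+\alpha\theta$. Since $\pi J=I$ and $\pi\theta=0$, we have $|X|\asymp|\xi|+|\alpha|\ge1$. Both $dx(v)$ and $dE(v')$ equal $X+o(|X|)$, so $\langle dx(v),dE(v')\rangle\sim|X|^2$. On the other hand, $|dx(v')|\le CR/\omega$ and $R\le\sigma$ give
$$|\langle dx(v'),dE(v)\rangle|\le C|X||E|/\omega=o(|X|).$$
But the form $\langle dx,dE\rangle=\langle dx,dx^+\rangle-\kappa_\rho\langle dx,dx\rangle$ is symmetric by Remark \ref{R.sym}. This contradiction shows that $e$ is negligible for some $H$-definable $T$.

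Now let $\rho$ be any radius, with center $h$, and put $V(u)=(T(u)-\pi h^+)/\rho^+-(u-\pi h)/\rho$. Then $V(u)=(\pi E_{\rho,h}-e)/\rho^+$ is $O(\mu)$ along $\U$ for every $\mu$. As $|V(u)|\in H\langle u\rangle$, it is summable over all of $\N$. With (\ref{E}) this gives the summability of $|e|/\rho^+$. Lemma \ref{L.gen}(ii), applied to $V$, gives (\ref{A}).\qed

We say that the radii {\em shrink fast} if for each $\rho$ there is a $\sigma$ with $\sigma/\rho$ summable. Otherwise they {\em shrink slowly}: for small $\rho$, no quotient $\sigma/\rho$ is summable. The ratio of consecutive terms of a bounded, positive, nonsummable element of $H$ tends to $1$. So in the slow case there is $\kappa\in H$ with $\kappa_\rho\sim\kappa$ for all small $\rho$.

\begin{lemma}\label{L.linear}
If the radii shrink slowly, there are a matrix $A_0$ with entries in $H$, a radius $\sigma$ and a summable $\nu$ such that $|DT-A_0|\le\nu\kappa$ on $B(u,\sigma)$.
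\end{lemma}
\proof Let $g$ be an entry of $A$ and $Q=|\nabla g|/\kappa\in H\langle u\rangle$. By Lemma \ref{L.gen}(ii) it suffices to show that $Q\sigma$ is summable for some $\sigma$; one then takes $A_0=DT(\pi h)$ for a good center $h$. Suppose that $\mu_\sigma:=Q\sigma$ is never summable. Lemma \ref{L.gen}(ii), applied to $g-\gamma$, shows that
\begin{equation}\label{far}
\mbox{for each }\gamma\in H,\qquad|g-\gamma|/\kappa\gg\mu_\rho\quad\mbox{for small }\rho.
\end{equation}
Since $\sigma/\rho=\mu_\sigma/\mu_\rho$, (\ref{A}) gives $|A-\kappa_\rho I|/\kappa\ll\mu_\rho$ for small $\rho$. It also gives $|A-\kappa_\rho I|/\kappa\to0$, because $\sigma/\rho$ is not summable. In view of (\ref{far}) with $\gamma=0$, the entry $g$ is diagonal, and
\begin{equation}\label{close}
g\sim\kappa,\qquad|g-\kappa_\rho|/\kappa\ll\mu_\rho\ll1\quad\mbox{for small }\rho.
\end{equation}

Let $a$ be a tame tuple from $H$ over which $T$ and $\kappa$ are defined. We construct bounded positive elements $\vartheta_0=1,\vartheta_1,\dots$ of $\R\langle a,u\rangle$, each of which is $\gg\mu_\rho$ for small $\rho$. Given $\vartheta_i$, write $\vartheta_i/Q=F(a,u)$ with $F$ definable, and put
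$$\vartheta_{i+1}=\frac1\kappa\Big|g-\frac{F(a^+,T(u))}{F(a,u)}\Big|\in\R\langle a,u\rangle.$$
Choose $\bar F\in H$ with $F(a,u)\sim\bar F$. For small $\rho$, the quotient $\rho/\bar F\sim\mu_\rho/\vartheta_i$ tends to $0$ and is not summable. So $\bar F$ is a radius and $\kappa_{\bar F}\sim\kappa$. The quotient $F(a,u)/\bar F$ has summable increments, and $F(a^+,T(u))/F(a^+,u^+)-1$ is summable by Lemma \ref{L.gen}(ii) and Proposition \ref{P.T}. Therefore $\vartheta_{i+1}$ differs from $|g-\kappa_{\bar F}|/\kappa$ by a summable element of $H\langle u\rangle$. By (\ref{far}) and (\ref{close}), for small $\rho$,
$$\mu_\rho\ll\vartheta_{i+1}\sim|\kappa_{\bar F}-\kappa_\rho|/\kappa\sim\log(\bar F/\rho)^+-\log(\bar F/\rho),$$
and $\vartheta_{i+1}\to0$. This completes the construction.

Let $S_i\in H$ be the partial sums of an element of $H$ that is $\sim\vartheta_i$. Then $S_i\to\infty$, and the last display gives $S_{i+1}\sim\log(\vartheta_i/\mu_\rho)$ for small $\rho$. As $\vartheta_i/S_i^2$ is summable, we have $\vartheta_i/S_i^2\ll\mu_\rho\ll\vartheta_{i+1}$. Thus $S_{i+1}=O(\log S_i)$. The increments of $S_{i+1}$ and of $\log S_i$ are asymptotic to $\vartheta_{i+1}$ and $\vartheta_i/S_i$, whose quotient has a limit. So $\vartheta_{i+1}=O(\vartheta_i/S_i)$. Altogether,
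$$\log(\vartheta_i/\vartheta_{i+1})\asymp\log S_i,\qquad\log S_{i+1}\ll\log S_i.$$
The infinitely many elements $\vartheta_i/\vartheta_{i+1}$ of $\R\langle a,u\rangle$ therefore have linearly independent valuations. This contradicts (F2).\qed

\begin{proposition}[normal form]\label{P.form}
There is a linear change of coordinates in $\R^m$, with entries in $H$ and bounded together with its inverse, after which the following holds. There are a diagonal matrix $\Delta$ with entries in $H$, an element $e_0\in H$ and $\sigma,\nu$ such that
\begin{equation}\label{form}
DT=(I+O(\nu))\,\Delta\,(I+O(\nu))+O(e_0)\quad\mbox{on }B(u,\sigma),
\end{equation}
and $e_0/\kappa_\rho$ is summable for all small $\rho$.
\end{proposition}
\proof {\em Slow case.} Let $\kappa_0$ be the first diagonal entry of $A_0$. By (\ref{A}) and Lemma \ref{L.linear}, for each small $\rho$,
\begin{equation}\label{k0}
(|A-\kappa_0I|+|\kappa_\rho-\kappa_0|)\,\sigma/\rho^+\quad\mbox{is summable for small }\sigma.
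\end{equation}
Since $w$ is flat, (\ref{w}) shows that $w^+-\kappa_0w$ is negligible. Apply Lemma \ref{L.lift} with $p=u$ to the maps $w$, $w^+-\kappa_0w$ and $e$. Along $\U$ it gives a lift $\ell$ such that, for some small $\rho$ and every $\mu$,
$$dx\circ\ell=J+O(|w|/\rho),$$
$$(dx^+-\kappa_0dx)\circ\ell=J^+A-\kappa_0J+O(\mu\kappa)=J(A-\kappa_0I)+O(\mu\kappa).$$
Let $J_0=Dz(\pi h)$ and $\Gamma_0=J_0^TJ_0$. Decreasing $\rho$ if needed, we have $J-J_0=O(|x-h|/\rho)$ for all good centers $h$. By (\ref{k0}) we can fix $h$ so that $|A-\kappa_0I|(|x-h|+|w|)/\rho\le\nu\kappa$. Remark \ref{R.sym} then shows that the antisymmetric part of $\Gamma_0A_0$ is $O(\mu\kappa)$ along $\U$ for every $\mu$. Its entries are in $H$, so it is $O(\nu\kappa)$. Hence $DT=\Gamma_0^{-1}S+O(e_0)$ on a ball, with $e_0=\nu\kappa$ and $S$ a symmetric matrix with entries in $H$.

{\em Fast case.} Apply Lemma \ref{L.lift} with $p=u$ to $w$, $w^+$ and $e$. For some $\sigma$ and every $\rho$ we get, along $\U$,
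$$dx\circ\ell=J+O(\rho/\sigma),\qquad dx^+\circ\ell=J^+A+O(\rho^+/\sigma).$$
As the radii shrink fast, we can choose $h$ and $\nu$ so that $dx\circ\ell$ and $J^+$ are within $\nu$ of $J_0=Dz(\pi h)$. Let $\Gamma_0=J_0^TJ_0$. By Remark \ref{R.sym} there is, along $\U$, a matrix $\Gamma$ with $|\Gamma-\Gamma_0|\le C\nu$ such that $\Gamma A$ is at distance $O(\rho^+/\sigma)$ from the symmetric matrices. The least such distance, over all $\Gamma$ with $|\Gamma-\Gamma_0|\le C\nu$, is an element of $H\langle u\rangle$. Let $e_0\in H$ be zero or $\sim$ to it. Then $e_0/\kappa_\rho=O(\rho/\sigma)$ is summable for small $\rho$. By definable choice and Lemma \ref{L.gen}, on a ball we have $DT=\Gamma^{-1}S+O(e_0)$, where $\Gamma$ and $S$ are $H$-definable functions, $\Gamma=\Gamma_0+O(\nu)$ and $S$ is symmetric.

{\em Diagonalization.} In both cases $\Gamma_0$ is bounded and $\Gamma_0\ge I$. Write $\Gamma_0^{-1/2}S\Gamma_0^{-1/2}=P\tilde\Delta P^T$ definably, with $P$ orthogonal and $\tilde\Delta$ diagonal. Let $P_0,\Delta$ be the values of $P,\tilde\Delta$ at a point of $H^m$ close enough to $u$. On a small ball, $P=P_0+O(\nu)$ and $\tilde\Delta=(I+O(\nu))\Delta$. This is trivial in the slow case, where $S$ is constant, and it follows from Lemma \ref{L.gen}(ii) in the fast case. The matrix $M=P_0^T\Gamma_0^{1/2}$ has bounded entries in $H$, so $M^+=(I+O(\nu))M$. Thus $M^+\,DT\,M^{-1}$ has the form (\ref{form}).\qed

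\subsection{Shadowing and the main theorem}

\begin{theorem}[non-oscillation]\label{T.main}
Assume $(\mathcal H)$. Then the coordinates of $(x_k)$ belong to every maximal Hardy field containing $(k)$. In particular, for each $p\in\N$ and each definable set $A\subset\R\times(\R^n)^{p+1}$, the set
$$\{k\in\N:\ (k,x_k,\dots,x_{k+p})\in A\}$$
is finite or cofinite.
\end{theorem}
\proof Suppose that $x\notin H^n$. We use the notation of Section \ref{S:rec} and the coordinates of Proposition \ref{P.form}. It suffices to find an exact orbit $\bar u^+=T(\bar u)$ with $\bar u-u$ flat. Indeed, by Lemma \ref{L.gen}(i), $(a,\bar u)$ is then non-oscillating for each tuple $a$ from $H$. So $\bar u\in H^m$ by (M), and the nowhere dense set $Y=\{\bar u\}$ violates Lemma \ref{L.gen}(i).

Call the coordinate $j$ {\em unstable} if $|\Delta_{jj}|\ge\kappa_\rho$ for some radius $\rho$, and {\em stable} otherwise. Write $d=(d',d'')$ for the stable and unstable parts of a vector. If $\rho_2\ll\rho_1$, then $\rho_2/\rho_1$ decreases, so $\kappa_{\rho_2}<\kappa_{\rho_1}$. Hence, for all small $\rho$, the stable entries of $\Delta$ are at most $\kappa_\rho$ and the unstable ones at least $\kappa_\rho$, in absolute value.

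Let $(\xi,\eta)$ be tangent to the graph of $T$ over $B(u,\sigma)$. By (\ref{form}),
$$\Delta(\xi+O(\nu|\xi|))=\eta+O(\nu|\eta|+e_0|\xi|).$$
Take the stable and the unstable rows, divide by $\rho^+$, and absorb the small multiples of $|\xi''|/\rho$ and $|\eta'|/\rho^+$. For each small $\rho$ we find a summable $\nu_\rho$ such that, for large $k$,
\begin{equation}\label{cone}
\frac{|\eta'|}{\rho^+}\le\frac{|\xi'|}\rho+\nu_\rho\Big(\frac{|\xi'|}\rho+\frac{|\eta''|}{\rho^+}\Big),\qquad
\frac{|\xi''|}{\rho}\le\frac{|\eta''|}{\rho^+}+\nu_\rho\Big(\frac{|\xi'|}\rho+\frac{|\eta''|}{\rho^+}\Big).
\end{equation}
In particular $v\mapsto(v',T(v)'')$ is a local diffeomorphism on $B(u,\sigma)$. Fix a small radius $\rho_1\ll\sigma$, and consider the product of the closed balls of radii $\rho_1,\rho_1^+$ centered at $u'$ and $T(u)''$. By (\ref{cone}), the lifts from $u$ of the segments issued from its center stay within $C\rho_1$ of $u$. So they exist on the whole segments, and they define a $C^1$ inverse on this product.

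Write a point near $u$ as $u+d$. We have shown that, given $d_k'$ and $d_{k+1}''$ with $|d_k'|\le\rho_{1,k}$ and $|d''_{k+1}|+|e_k|\le\rho_{1,k+1}$, the equation
\begin{equation}\label{orbit}
u_{k+1}+d_{k+1}=T_k(u_k+d_k)
\end{equation}
has a solution $(d_k'',d_{k+1}')=\Xi_k(d_k',d_{k+1}'')$, with $\Xi_k$ continuous. Put $\hat d_k=d_k/\rho_k$ and $\hat e_k=e_k/\rho_{k+1}$. Integrating (\ref{cone}) along a segment we obtain, for each small $\rho$ and all $k$ beyond some $k(\rho)$,
\begin{equation}\label{levinson}
\max\big(|\hat d_{k+1}'|-|\hat d_k'|,\ |\hat d_k''|-|\hat d_{k+1}''|\big)\le\nu_{\rho,k}\big(|\hat d_k'|+|\hat d_{k+1}''|\big)+2|\hat e_k|.
\end{equation}

First take $\rho=\rho_1$. The sequence $\eps_k=2\nu_{\rho_1,k}+2|\hat e_k|$ is summable by Proposition \ref{P.T}. Choose $k_0\ge k(\rho_1)$ with $\sum_{k\ge k_0}\eps_k\le1/2$. For $M>k_0$ consider the compact convex set of the $(d_k)_{k_0\le k\le M}$ such that
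$$|\hat d_k'|\le\sum_{k_0\le j<k}\eps_j,\qquad|\hat d_k''|\le\sum_{k\le j<M}\eps_j.$$
Replace simultaneously every pair $(d_k'',d_{k+1}')$ by $\Xi_k(d_k',d_{k+1}'')$. By (\ref{levinson}) this maps the set continuously into itself. Brouwer's theorem gives a solution of (\ref{orbit}) on $[k_0,M]$ with $d''_M=0$ and $|d_k|\le\rho_{1,k}$.

Now take any smaller radius $\rho$, and choose $k_1\ge\max(k_0,k(\rho))$ with $\sum_{k\ge k_1}\nu_{\rho,k}\le1/4$. Let $D$ be the maximum of the $|\hat d_k'|$ and $|\hat d_k''|$ over $k_1\le k\le M$. Summing (\ref{levinson}) forward for the stable part and backward for the unstable part gives
$$D\le\rho_{1,k_1}/\rho_{k_1}+D/2+2\sum_{k\ge k_1}|\hat e_k|.$$
So $D$ is bounded independently of $M$. Let $M\to\infty$ along a subsequence on which each $d_k$ converges. The limit solves (\ref{orbit}) for all $k\ge k_0$, and it is $O(\rho)$ for every radius $\rho$. Thus $\bar u=u+d$ is the required orbit.

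Hence $x\in H^n$. The last claim follows because $H$ contains $(k)$ and is stable under the shift.\qed

\section{Examples and applications}\label{S:appli}

\subsection{Identification and asymptotics}

\begin{corollary}[finite identification]\label{C.ident}
Assume $(\mathcal H)$. For every finite definable partition of $\R^n$, all but finitely many $x_k$ lie in the same piece. In particular the support and the signs of $x_k$, its rank if it is a matrix, and the set of those among finitely many definable constraints that are active at $x_k$, are constant for large $k$.
\end{corollary}
\proof Apply Theorem \ref{T.main} to each piece.\qed

In degenerate problems the limit need only lie in the closure of the identified piece. For instance, the proximal iterates of $x^2$ on $[0,+\infty)$ from $x_0>0$ never reach $0$.

\begin{corollary}[monotonicity, tangents and rates]\label{C.asym}
Assume $(\mathcal H)$, and assume that $(x_k)$ is not eventually constant.

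{\rm(i)} For each definable function $g$, the sequence $g(k,x_k,\dots,x_{k+p})$ is eventually constant or eventually strictly monotone.

{\rm(ii)} The unit steps $(x_{k+1}-x_k)/|x_{k+1}-x_k|$ are defined for large $k$, and they form a sequence of finite length.

{\rm(iii)} Either $|x_k|\to\infty$ and $x_k/|x_k|$ converges, or $(x_k)$ has finite length. In the second case, with $x_\infty$ the limit, the three sequences
$$\frac{x_k-x_\infty}{|x_k-x_\infty|},\qquad\frac{|x_{k+1}-x_\infty|}{|x_k-x_\infty|},\qquad\frac{\log|x_k-x_\infty|}{\log k}$$
converge, in the unit sphere, in $[0,1]$ and in $[-\infty,0]$ respectively.
\end{corollary}
\proof A nonzero element of $H$ eventually has a constant strict sign, and a bounded one has summable increments. All the sequences considered have their coordinates in $H$, except possibly the last one. For that one, compare $|x_k-x_\infty|$ with $k^q\in H$ for each rational $q$.\qed

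Since one field $H$ contains all the sequences at once, Theorem \ref{T.main} also applies jointly to several runs of several algorithms. Thus, of two runs on the same definable objective, one has a value at most that of the other at all late iterations.

\subsection{Algorithms covered}

\begin{example}[Proximal and gradient methods]{\rm
Let $\lambda_k=\lambda(k)>0$ with $\lambda$ definable. Then $(\mathcal H)$ holds for every sequence generated by (\ref{prox}) with $f$ proper and definable, since $x_{k+1}$ attains the supremum that defines $\varphi_k(x_k)$.

For the gradient method, suppose that the iterates lie in a closed convex definable set $D$ on which $f$ is definable and $\nabla f$ is $L$-Lipschitz, and that $\lambda_k\le1/L$. Take $\varphi_k=\frac12|\cdot|^2-\lambda_kf$ on $D$ and $+\infty$ outside. With $D$ a closed ball, this applies to every real-analytic $f$, in the globally subanalytic structure. So a gradient sequence in $D$ meets an analytic subset of $\R^n$ finitely often, or ends up inside it.}
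\end{example}

\begin{example}[Sparse recovery and rank reduction]{\rm
Let $Q(x)=\frac12\langle Mx,x\rangle+\langle q,x\rangle$ with $M$ symmetric, let $f$ be proper and definable, and let $\lambda>0$ be such that $B=I-\lambda M$ is positive definite. The forward-backward method
$$x_{k+1}\in\argmin\Big\{f(y)+\frac1{2\lambda}|y-x_k+\lambda\nabla Q(x_k)|^2:\ y\in\R^n\Big\}$$
satisfies $x_{k+1}\in\partial\varphi(Bx_k-\lambda q)$, with $\varphi$ the convex function attached to (\ref{prox}). Hence $B^{1/2}x_k$ satisfies $(\mathcal H)$ for the function $\varphi(B^{1/2}\cdot-\lambda q)$.

This covers least squares penalized by $\ell^0$, by $\ell^p$ with $p>0$ rational, by total variation, by the nuclear norm or by the rank. It also covers least squares under any closed semialgebraic constraint, such as a rank bound on correlation matrices. In each case the support, the jump set or the rank of the iterates freezes after finitely many steps, for all data and all starting points.}
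\end{example}

\begin{example}[Coupled problems and feasibility]{\rm
Let $f(x)+\langle x,Ny\rangle+g(y)$ be a structured function as in \cite{ABRS}, with $f,g$ definable; any quadratic coupling reduces to this form. Update the two blocks {\em simultaneously} by proximal steps of constant sizes $\lambda,\mu$, where $\lambda\mu|N|^2<1$. After rescaling the blocks, this is the previous example, so the sequence does not oscillate.

For nonempty closed definable sets $C_1,\dots,C_r$, the projection $P_{C_i}$ is contained in the subdifferential of the convex function $\varphi^i=\frac12(|\cdot|^2-\dist^2(\cdot,C_i))$. So the method of averaged projections $x_{k+1}\in\frac1r\sum_iP_{C_i}(x_k)$ satisfies $(\mathcal H)$. The same is true of alternating projections $x_{k+1}\in P_DP_{C_1}(x_k)$ with $D$ affine: place the origin in $D$ and take $\varphi^1\circ P_D$. No transversality is needed.}
\end{example}

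\begin{remark}{\rm
(a) The bound $\lambda_k\le1/L$ is sharp. For $f(x)=Lx^2/2$ and a constant stepsize in $(1/L,2/L)$, the gradient iterates converge with alternating signs.

(b) The stepsizes cannot be arbitrary numbers in a compact interval, although this suffices for convergence. Apply (\ref{prox}) to $f(x,y)=x^2/2+y^2$ from $(1,1)$. A step with $\lambda=1$ divides $(x,y)$ by $(2,3)$, and a step with $\lambda=2$ divides it by $(3,5)$. So $y^2/x^3$ is multiplied by $8/9$ or by $27/25$ at will, and the sequence can cross the curve $y^2=x^3$ infinitely often.

(c) Theorem \ref{T.main} gives no bound on the identification time. It does not cover structures that define the exponential, forward-backward splitting with a nonquadratic smooth part, or the Gauss-Seidel ordering of the two blocks used in \cite{ABRS}. We do not know whether non-oscillation persists in these cases.}
\end{remark}

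\begin{thebibliography}{99}

\bibitem{AMA}{\sc Absil, P.-A., Mahony, R., Andrews, B.,} Convergence of the iterates of descent methods for analytic cost functions, SIAM J. Optim. {\bf 16} (2005), pp. 531--547.

\bibitem{ADH}{\sc Aschenbrenner, M., van den Dries, L., van der Hoeven, J.,} {\it Asymptotic Differential Algebra and Model Theory of Transseries}, Annals of Mathematics Studies {\bf 195}, Princeton University Press, 2017.

\bibitem{AB}{\sc Attouch, H., Bolte, J.,} On the convergence of the proximal algorithm for nonsmooth functions involving analytic features, Math. Program. {\bf 116} (2009), pp. 5--16.

\bibitem{ABRS}{\sc Attouch, H., Bolte, J., Redont, P., Soubeyran, A.,} Proximal alternating minimization and projection methods for nonconvex problems: an approach based on the Kurdyka-\L ojasiewicz inequality, Math. Oper. Res. {\bf 35} (2010), pp. 438--457.

\bibitem{ABS}{\sc Attouch, H., Bolte, J., Svaiter, B.F.,} Convergence of descent methods for semi-algebraic and tame problems, Math. Program. {\bf 137} (2013), pp. 91--129.

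\bibitem{BBMS}{\sc B\'egout, P., Bolte, J., Mariotti, T., Silva, F.,} Gradient extremals, talwegs, valleys, and directional alignment for generic gradient descent, arXiv:2604.11213.

\bibitem{BL}{\sc Benzaid, Z., Lutz, D.A.,} Asymptotic representation of solutions of perturbed systems of linear difference equations, Stud. Appl. Math. {\bf 77} (1987), pp. 195--221.

\bibitem{Bosh}{\sc Boshernitzan, M.,} Discrete ``orders of infinity'', Amer. J. Math. {\bf 106} (1984), pp. 1147--1198.

\bibitem{CH}{\sc Choi, B., Hung, P.-K.,} Thom's gradient conjecture for nonlinear evolution equations, arXiv:2405.17510.

\bibitem{DJK}{\sc Do, T., Jentzen, A., Kuckuck, B.,} On the gradient conjecture at infinity: finite spherical length for gradient trajectories of definable potentials, arXiv:2610.29211.

\bibitem{DriesT}{\sc van den Dries, L.,} $T$-convexity and tame extensions II, J. Symbolic Logic {\bf 62} (1997), pp. 14--34.

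\bibitem{Dries}{\sc van den Dries, L.,} {\it Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.

\bibitem{DM}{\sc van den Dries, L., Miller, C.,} Geometric categories and o-minimal structures, Duke Math. J. {\bf 84} (1996), pp. 497--540.

\bibitem{FMP}{\sc Fadili, J., Malick, J., Peyr\'e, G.,} Sensitivity analysis for mirror-stratifiable convex functions, SIAM J. Optim. {\bf 28} (2018), pp. 2975--3000.

\bibitem{GS}{\sc Grandjean, V., Sanz, F.,} On restricted analytic gradients on analytic isolated surface singularities, arXiv:1105.3888.

\bibitem{HL}{\sc Hare, W.L., Lewis, A.S.,} Identifying active constraints via partial smoothness and prox-regularity, J. Convex Anal. {\bf 11} (2004), pp. 251--266.

\bibitem{Kur}{\sc Kurdyka, K.,} On gradients of functions definable in o-minimal structures, Ann. Inst. Fourier {\bf 48} (1998), pp. 769--783.

\bibitem{KMP}{\sc Kurdyka, K., Mostowski, T., Parusi\'nski, A.,} Proof of the gradient conjecture of R. Thom, Ann. of Math. {\bf 152} (2000), pp. 763--792.

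\bibitem{KP}{\sc Kurdyka, K., Parusi\'nski, A.,} Quasi-convex decomposition in o-minimal structures. Application to the gradient conjecture, Adv. Stud. Pure Math. {\bf 43} (2006), pp. 137--177.

\bibitem{LFP}{\sc Liang, J., Fadili, J., Peyr\'e, G.,} Activity identification and local linear convergence of forward-backward-type methods, SIAM J. Optim. {\bf 27} (2017), pp. 408--437.

\bibitem{Loja}{\sc \L ojasiewicz, S.,} Une propri\'et\'e topologique des sous-ensembles analytiques r\'eels, in: {\it Les \'Equations aux D\'eriv\'ees Partielles}, CNRS, Paris, 1963, pp. 87--89.

\bibitem{Sanz}{\sc Sanz, F.,} Non oscillating solutions of analytic gradient vector fields, Ann. Inst. Fourier {\bf 48} (1998), pp. 1045--1067.

\bibitem{Wright}{\sc Wright, S.J.,} Identifiable surfaces in constrained optimization, SIAM J. Control Optim. {\bf 31} (1993), pp. 1063--1079.

\end{thebibliography}
\end{document}
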